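# Power savings for the L¹ norms of quasimodes in negative curvature

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ with sectional curvatures in $[-b^2,-a^2]$, where $0<a\le b$. Let $P=\sqrt{-\Delta}$ and
$$\Lambda(\lambda,\delta)=\sup\{\|\Phi\|_2/\|\Phi\|_1:\ \Phi\ne0,\ \operatorname{Spec}_P\Phi\subset[\lambda,\lambda+\delta]\}.$$

**Previous results.** Sogge and Zelditch [SZ] proved $\Lambda(\lambda,1)\lesssim\lambda^{(n-1)/4}$ on every closed manifold. In negative curvature, Huang and Sogge [HS1, HS2] proved
$$\Lambda(\lambda,\delta)\le C_N\lambda^{(n-1)/4}\delta^N\qquad\text{for all }N,\quad 1/\log\lambda\le\delta\le1 .$$
This gains arbitrary powers of $\log\lambda$. It follows by Hölder's inequality from their sharp $L^q$ bounds, which Zhang [Z] recently extended to manifolds with Anosov geodesic flow.

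Zhang's estimates [Z, (2.17), (2.20)] track the dependence on $q$. Taking $q-2=C/\log\lambda$ in them gives a saving $\lambda^{-c}$ when $\delta=1/\log\lambda$. Here $c=c(M)>0$ is unspecified, and the error term in [Z, (2.17)] limits this argument to $c\le1/32$. This is the strongest general bound I know. For Hecke–Maass forms, explicit savings follow from arithmetic $L^q$ bounds; see [GWX].

**New results.** In each statement $\epsilon>0$ is arbitrary and $\lambda\to\infty$.

**Theorem 1.** Let $\delta(\lambda)=o(1/\log\log\lambda)$, for example $\delta(\lambda)=1/\log\lambda$. Then
$$\Lambda(\lambda,\delta(\lambda))=O(\lambda^{\kappa+\epsilon}),\qquad \kappa=\frac{n-1}4-\frac18\Big(1+(n-2)\frac ab\Big).$$
On surfaces of constant negative curvature this holds with $\kappa=\frac1{20}$.

The exponent therefore drops by at least $1/8$ on every negatively curved manifold. It is halved, to $(n-1)/8$, on hyperbolic manifolds. On hyperbolic surfaces it drops from $1/4$ to $1/20$. These bounds apply in particular to every eigenfunction.

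**Theorem 2.** Fix any $\delta>0$, and define $\theta\in(0,1)$ by $\theta-1-\log\theta=6\pi\delta/a$. Then
$$\Lambda(\lambda,\delta)=O\big(\lambda^{\frac{n-1}4(1-\frac{\theta a}{2b})+\epsilon}\big).$$

So there is a power saving even for unit windows, where the $L^q$ bounds for $q>2$ admit no improvement. Since $\theta\to1$ as $\delta\to0$, the exponent $(n-1)/8$ holds in constant curvature for every $\delta(\lambda)\to0$.

Huang and Sogge [HS2, §4] ask for matching bounds in negative curvature. They also ask for a version of their theorem for quasimodes defined by the size of $(\Delta+\lambda^2)\Phi$. For that class, put
$$\Lambda^*(\lambda,w)=\sup\Big\{\frac{\|\Phi\|_2}{\|\Phi\|_1}:\ \Phi\neq0,\ \|(\Delta+\lambda^2)\Phi\|_2\le\frac{2w\lambda}{\log\lambda}\|\Phi\|_2\Big\}.$$

**Theorem 3.** For every fixed $w>0$,
$$\Lambda^*(\lambda,w)=O\big(\lambda^{\frac{n-1}4(1-a\min\{\frac\pi w,\frac1{2b}\})+\epsilon}\big).$$
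If the curvature is $-1$ and $w\ge2\pi$, the exponent is exact:
$$\Lambda^*(\lambda,w)=\lambda^{\frac{n-1}4(1-\frac\pi w)+o(1)}.$$

I do not claim that the exponents in Theorems 1 and 2 are optimal.

**Method.** A small $L^1$ norm forces almost all of the $L^2$ mass into a small set $E$. By refined decoupling, almost all of the mass is then carried by wave packets whose tubes meet $E$ substantially. A propagated packet spreads over essentially disjoint tubes, and few of these can have that property.

Summing hyperbolic dispersion bounds over trajectories is an idea of Anantharaman and Nonnenmacher [A, AN]. Trajectory-dependent stopping times were used by Rivière [R].

## 2. Notation and cited tools

Write
$$d=n-1,\quad L=\log\lambda,\quad r=\lambda^{-1/2},\quad\rho=r\lambda^{\varepsilon},\quad U(t)=e^{-it(P-\lambda)}.$$
The small parameter $\varepsilon>0$ is always chosen last. The notation $A\lessapprox B$ means $A\le C_\varepsilon\lambda^{C\varepsilon}B$ with $C$ independent of $\varepsilon$. Constants may depend on other fixed parameters, such as a number of steps $m$. We identify vectors with covectors and write $M=\Gamma\backslash\widetilde M$.

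### Wave packets

Choose a real $h\in C_c^\infty(-1,1)$ with $\sum_kh(t-k)^2=1$. By Fourier series, the functions
$$h_{k,l}(t)=(2\pi r)^{-1/2}h(t/r-k)e^{ilt/r},\qquad k,l\in\mathbb Z,$$
form a Parseval frame of $L^2(\mathbb R)$. Take a finite atlas and smooth real cutoffs with $\sum\chi_i^2=1$. Then
$$\varphi_z(y)=\chi_i(y)(\det g(y))^{-1/4}\prod_{j=1}^nh_{k_j,l_j}(y_j),\qquad z=(i,k,l),$$
is a Parseval frame of $L^2(M)$, from which we discard the zero functions.

Associate with $z$ the phase-space point $(x_z,\xi_z)=(rk,rl)$ and the unit-speed geodesic $\gamma_z$ it determines. Let
$$Z=\{z:\ \big||\xi_z|_g-1\big|\le\rho\},\qquad Wf=(\langle f,\varphi_z\rangle)_{z\in Z}.$$
Then $\|W\|\le1$ and $\#Z\lesssim\lambda^n$. A phase-space ball of radius $O(\rho)$ contains $\lessapprox1$ indices.

Fix a small $r_0>0$ and $0\le\psi\in C_c^\infty(r_0/2,r_0)$ with integral one. Put $S=\int\psi(t)U(t)\,dt$, so that $\|S\|\le1$. For windows of width $\delta$ we take $r_0\delta\le1$, which gives $\|S\Phi\|_2\ge\frac12\|\Phi\|_2$.

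By [S1, Lemma 5.1.3], $S$ has kernel
$$\lambda^{d/2}e^{i\lambda\operatorname{dist}(x,y)}q(x,y)\tag{1}$$
up to an operator of norm $O(\lambda^{-\infty})$. Here $q$ is bounded in $C^\infty$ and supported where $r_0/4\le\operatorname{dist}(x,y)\le3r_0$. The same holds for $U(t)S$, uniformly for $0\le t\le r_0$.

Since $|\nabla\operatorname{dist}|_g=1$, integration by parts shows that the adjoint of (1) maps $\varphi_z$, for $z\notin Z$, to $O(\lambda^{-N}(1+|\xi_z|)^{-N})$ for every $N$. Hence $W^*WS=S+O(\lambda^{-\infty})$.

Fix $\zeta\in C_c^\infty((1/2,2);[0,1])$ equal to one near $1$, and define the contraction
$$\mathbf U_\tau=W\zeta(P/\lambda)U(\tau)W^*\quad\text{on }\ell^2(Z).$$
Because $S$ commutes with $U(t)$,
$$\mathbf U_\tau WU(t)S=WU(t+\tau)S+O(\lambda^{-\infty}).\tag{2}$$

### Refined decoupling

Let $\phi(x,y')$, with $x\in\mathbb R^n$ and $y'\in\mathbb R^d$, be a smooth phase whose mixed Hessian has rank $d$. Assume that each hypersurface $y'\mapsto\nabla_x\phi(x,y')$ has definite second fundamental form. For a smooth amplitude $q$ with small support, set
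$$\mathcal Hf(x)=\lambda^{d/2}\int e^{i\lambda\phi(x,y')}q(x,y')f(y')\,dy'.$$
Label the $d$-fold tensor products of the $h_{k,l}$ as $h_T$, where $T$ is the tube
$$T=\{x:|\nabla_{y'}\phi(x,rk)+rl|\le\rho\}$$
in the $x$-patch. Each $\mathcal Hh_T$ is $O(r^{-d/2})$, and is $O(\lambda^{-\infty})$ off $T$.

Let $p=2(n+1)/(n-1)$. Suppose $Y$ is a union of $r$-cubes, each meeting at most $\mu$ tubes of a family $\mathbb T$. If $|c_T|\le1$, then
$$\Big\|\sum_{T\in\mathbb T}c_T\mathcal Hh_T\Big\|_{L^p(Y)}\lessapprox\mu^{\frac12-\frac1p}\,r^{-d/2}(r^d\#\mathbb T)^{1/p}.\tag{3}$$
The constants are uniform over compact families of phases and bounded families of amplitudes.

This is the refined decoupling theorem of Iosevich, Liu and Xi [ILX], with the trivial $L^p$ bound for each packet inserted; see also [GWX]. The Euclidean case is [GIOW, Theorem 4.2].

### Jacobi fields

For a unit vector $v$, let $\mathcal J_v(t)$ be the normal Jacobi matrix along $\gamma_v$ with $\mathcal J_v(0)=0$ and $\mathcal J_v'(0)=I$. By the comparison theorems, its singular values lie between $\sinh(at)/a$ and $\sinh(bt)/b$, and
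$$a\le\mathcal J_v'\mathcal J_v^{-1}\le b\coth bt.$$
On $\widetilde M$ put $J(\gamma_v(0),\gamma_v(t))=\det\mathcal J_v(t)$.

The Riccati solution $\mathcal J_v'\mathcal J_v^{-1}$ converges exponentially to the shape operator of the unstable horosphere. The trace $\mathfrak m$ of that operator is continuous on $S^*M$, and
$$\log\det\mathcal J_v(t)=\int_0^t\mathfrak m(\dot\gamma_v(s))\,ds+O(1),\qquad t\ge1.\tag{4}$$

## 3. A small L¹ norm forces concentration on heavy packets

Let $\|\Phi\|_2=1$, $\|\Phi\|_1=1/K$, and $\lambda^{-1}\le\nu\le1$. The set $E=\{|\Phi|>\nu^2K\}$ satisfies
$$|E|\le\nu^{-2}K^{-2},\qquad\|1_{M\setminus E}\Phi\|_2\le\nu.\tag{5}$$
Let $T_z$ be the $C_1\rho$-neighbourhood of $\gamma_z([-3r_0,3r_0])$, with $C_1$ a large constant. Put $\eta=\nu^{n+1}$ and define the set of *heavy* indices
$$X=\{z\in Z:\ |E\cap T_z|\ge\eta r^d\}.$$
Let $\Pi$ be the coordinate projection of $\ell^2(Z)$ onto $\ell^2(X)$.

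**Lemma 1.** For $0\le t\le r_0$ we have $\|(1-\Pi)WU(t)S\Phi\|\lessapprox\nu$.

The passage from (3) to a weighted $L^2$ bound below follows Carbery, Iliopoulou and Wang [CIW].

*Proof.* We use only (1), so we may take $t=0$. By (5) and duality, it suffices to prove
$$\Big\|S^*\sum_{z\in Z\setminus X}c_z\varphi_z\Big\|_{L^2(E)}\lessapprox\nu\|c\|_{\ell^2}.\tag{6}$$

Fix a chart, and split the amplitude of $S^*$ into finitely many pieces with small support. On each piece, after relabelling coordinates, the geodesics from $x$ to $y$ are uniformly transverse to the slices $y_n=s$. The phases
$$\phi_s(x,y')=-\operatorname{dist}(x,(y',s))$$
satisfy the hypotheses of (3), because $\nabla_x\phi_s$ parametrizes part of the ellipsoid $S_x^*M$. Absorb the smooth factors of $\varphi_z$ into the amplitude, and call the resulting operators $\mathcal H_s$.

By integration by parts, we may discard $z$ unless $|\nabla_y\operatorname{dist}(x,x_z)-\xi_z|\le\rho$ for some $x$ in the patch. On the small cap of directions involved, a unit covector is a Lipschitz function of its first $d$ components. So whenever a remaining $\varphi_z$ has a nonzero slice at $y_n=s$, the $O(r)$-neighbourhood of the corresponding tube $T$ lies in $T_z$.

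The function to be estimated is now $\int\sum_Tc_T(s)\mathcal H_sh_T\,ds$. The frame property in the last variable gives
$$\int\sum_T|c_T(s)|^2ds\le\|c\|_{\ell^2}^2.$$

Fix $s$. Discard coefficients smaller than $\lambda^{-10n}$ times the largest, and split the rest into $O(L)$ dyadic classes. Normalize one class $\mathbb T$ so that $1/2\le|c_T|\le1$.

For dyadic $\mu\ge1$, let $Y_\mu$ be the union of the grid $r$-cubes meeting between $\mu$ and $2\mu$ of its tubes. None of the indices is heavy, so
$$\mu|E\cap Y_\mu|\lesssim\eta r^d\#\mathbb T.$$
Hölder's inequality and (3) bound the $L^2(E\cap Y_\mu)$ norm of this class by
$$\lessapprox(\mu|E\cap Y_\mu|)^{\frac12-\frac1p}r^{-d/2}(r^d\#\mathbb T)^{1/p}\lesssim\eta^{\frac1{n+1}}(\#\mathbb T)^{1/2}=\nu(\#\mathbb T)^{1/2}.$$
The contribution from outside the tubes is negligible. Sum over $\mu$ and over the classes, then integrate in $s$. This proves (6). ∎

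## 4. Propagation and counting

Indices, packets and tubes lift to $\widetilde M$. For lifts of elements of $Z$, write $z\to z'$ if both of the following hold, with $C_2$ a large constant:

* $|\operatorname{dist}(x_z,x_{z'})-\tau|\le C_2\rho$;
* the geodesic from $x_z$ to $x_{z'}$ has initial and final directions within $C_2\rho$ of $\xi_z$ and $\xi_{z'}$.

**Lemma 2.** There is $c_0=c_0(M)>0$, independent of $\varepsilon$, with the following property. For $10\le\tau\le c_0L$ we have $\mathbf U_\tau=\mathbf V_\tau+O(\lambda^{-1})$ in operator norm, where
$$|\mathbf V_\tau(z',z)|\lesssim\sum_{\tilde z':\ \tilde z\to\tilde z'}J(x_{\tilde z},x_{\tilde z'})^{-1/2}.$$
Here $\tilde z$ is a fixed lift of $z$, and $\tilde z'$ runs over the lifts of $z'$.

*Proof.* Take a cutoff $\chi\in C_c^\infty(-1,1)$ equal to one near $0$. By the spectral theorem,
$$\zeta(P/\lambda)e^{-i\tau P}=\frac\lambda\pi\int\chi(s)\hat\zeta(\lambda s)\cos((\tau-s)P)\,ds+O(\lambda^{-\infty}).$$
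The kernel of the integral is the sum over $\Gamma$ of the corresponding kernel $\mathcal K$ on $\widetilde M$. That kernel vanishes when $D=\operatorname{dist}(x,y)>\tau+1$.

We use the Hadamard parametrix with its standard exponential bounds [B, S2, K]. For $t>0$, the cosine kernel on $\widetilde M$ is a finite sum of constant multiples of
$$u_j(x,y)\,t\,\frac{(t^2-D^2)_+^{j-\frac{n+1}2}}{\Gamma(j-\frac{n-1}2)},$$
plus a remainder with any prescribed finite number of derivatives bounded by $Ce^{Ct}$. Here $u_0=D^{d/2}J^{-1/2}$. Each fixed derivative of $u_j$ is $O(e^{CD})$, and so is each fixed derivative of $D$ when $D\ge1$. By Jacobi field comparison, the second derivatives of $D$ are uniformly bounded for $D\ge1$.

Fix $N=n+2$. All moments of $\hat\zeta$ vanish. For small $c_0$, the remainder and the region $D<\tau-2$ therefore contribute $O(\lambda^{-N})$.

Where $|D-\tau|\le2$, expand $t(t+D)^{j-(n+1)/2}$ at $t=\tau$ to fixed order, and take the Fourier transform of the homogeneous distributions in $t-D$. This gives
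$$\mathcal K=\lambda^{\frac{n+1}2}\int e^{i\lambda\sigma(D-\tau)}A(x,y,\sigma)\,d\sigma+O(\lambda^{-N}).$$
The amplitude is supported in $1/2<\sigma<2$. For small $c_0$ it satisfies
$$|A|\lesssim J^{-1/2},\qquad|\partial^\alpha A|\le C_\alpha e^{C_\alpha\tau}.$$
A fixed number of integrations by parts in $\sigma$ shows that $\mathcal K=O(\lambda^{-N})$ when $|D-\tau|\ge r$.

In a remaining matrix element $\langle\mathcal K\varphi_z,\varphi_{z'}\rangle$, substitute $x=x_{z'}+rv'$ and $y=x_z+rv$. Replace $D$ and $A$ by their Taylor polynomials in $(v,v')$ of a fixed high degree. For small $c_0$, the following hold:

* the resulting error is $O(\lambda^{-N})$;
* the coefficients of degree at least two in the polynomial for $\lambda D$ are $O(1)$;
* all coefficients in the polynomial for $A$ are $O(J^{-1/2})$.

No further restriction on $c_0$ is needed. Integration by parts in $(v,v')$ now bounds the main term, for every $k$, by
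$$C_kJ^{-1/2}r^{-1}\int_{1/2}^2\Big(1+\frac{|\sigma\nabla_xD-\xi_{z'}|+|\sigma\nabla_yD+\xi_z|}r\Big)^{-k}d\sigma,$$
with everything evaluated at $(x_{z'},x_z)$. This is $O(J^{-1/2})$. Since $\xi_z$ and $\xi_{z'}$ have length $1+O(\rho)$, it is $O(\lambda^{-\infty})$ unless $z\to z'$.

Finally, there are $O(e^{C\tau})=O(\lambda)$ relevant lifts, and $\#Z\lesssim\lambda^n$. The errors thus have total operator norm $O(\lambda^{-1})$. ∎

A *chain* is a sequence $z_0\to\dots\to z_j$ of lifted indices. Write $x_i=x_{z_i}$. The *weight* of the chain is $\prod_iJ(x_{i-1},x_i)^{-1/2}$. We consider only chains with at most $m$ steps, where $m$ is fixed.

**Lemma 3.** Let $\gamma$ be the unit-speed geodesic from $x_0$ through $x_j$, and let $t=j\tau$.

1. Each $z_i$ is within $O(\rho)$ of $\dot\gamma(i\tau)$ in phase space. In particular, there are $\lessapprox1$ chains with given endpoints.
2. The weight is $O(e^{-dat/2})$. It also equals $\exp\big(-\frac12\int_0^t\mathfrak m(\dot\gamma)+o(L)\big)$.

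*Proof.* Geodesic triangles in $\widetilde M$ have angle sum at most $\pi$. So if one angle is $\pi-O(\rho)$, the other two are $O(\rho)$. By induction on $i'-i$, the directions of $[x_i,x_{i'}]$ at its endpoints are within $O(\rho)$ of $\xi_{z_i}$ and $\xi_{z_{i'}}$.

The triangle $x_0x_ix_j$ thus has angle $\pi-O(\rho)$ at $x_i$. Comparison with curvature $-a^2$ places $x_i$ within $O(\rho)$ of $[x_0,x_j]$. Applying this to subchains shows that lengths add up to an error $O(\rho)$. Hence $x_i$ is within $O(\rho)$ of $\gamma(i\tau)$.

The radial vector field from $x_0$ is uniformly Lipschitz outside the unit ball. This gives the claim about directions and proves part 1.

Part 2 follows from $J\gtrsim e^{da\tau}$ on each step, together with (4), convexity of the distance, and uniform continuity of $\mathfrak m$. ∎

Let $\Omega(z_0)$ be a cap of unit vectors at $x_0$, of radius $C_m\rho$ about the direction of $\xi_{z_0}$. Choose $C_m$ so that it contains $\dot\gamma(0)$ for every chain starting at $z_0$. Set
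$$\mathcal N=\nu^{-(n+3)}K^{-2}\lambda^{d/2}.$$

**Lemma 4.** Suppose the points $\gamma_v(j\tau)$, $v\in\Omega(z_0)$, lie in a ball of radius one. Then the number of $j$-step chains from $z_0$ ending at a heavy index is $\lessapprox\mathcal N$. The same holds with time reversed.

*Proof.* The tubes $T_{z_j}$ of the possible endpoints lie in a ball of bounded radius. The lift of $E$ has measure $O(|E|)$ in this ball.

Suppose $y\in T_{z_j}$. By Lemma 3 and the Lipschitz bound for the radial field, $z_j$ is within $O(\rho)$ of the tangent vector at time $j\tau$ to the ray from $x_0$ through $y$. So each point lies in $\lessapprox1$ of these tubes.

Each heavy tube contains measure at least $\eta r^d$ of the lift of $E$. By (5), the number of heavy endpoints is therefore $\lessapprox|E|/(\eta r^d)\le\mathcal N$. Now apply part 1 of Lemma 3. The argument is symmetric under time reversal. ∎

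**Corollary 5.** Fix $m$ and $\beta<1/(2b)$. If $10\le\tau\le c_0L$ and $t=m\tau\le\beta L$, then
$$\|\Pi\mathbf U_\tau^m\Pi\|+\|(\Pi\mathbf U_\tau\Pi)^m\|\lessapprox\mathcal Ne^{-dat/2}+\lambda^{-1}.$$

*Proof.* Replace $\mathbf U_\tau$ by $\mathbf V_\tau$. For small $\varepsilon$ we have $\rho e^{bt}\to0$, so Lemma 4 applies in both time directions. All absolute row and column sums are then $\lessapprox\mathcal Ne^{-dat/2}$. Apply Schur's test. ∎

## 5. Proof of Theorem 1

Suppose that along a sequence $\lambda\to\infty$ there are normalized quasimodes with $K\ge\lambda^{\kappa+\alpha}$, where $0<\alpha<1/10$. Set
$$\nu=\lambda^{-\alpha/(2n+6)},\qquad\tau=\min\{c_0,\alpha/(10db)\}L,\qquad R=m\tau.$$
The integer $m$ will be large and fixed.

### Concentration persists

The vector-valued function $G(t)=(1-\Pi)WU(t)S\Phi$ is entire, and $\|G(t)\|\le e^{\delta|t|}$. By Lemma 1, $\|G\|\le\nu^{1/2}$ on $[0,r_0]$ when $\varepsilon$ is small and $\lambda$ is large.

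Consider the disc $|t|<2R$ slit along $[0,r_0]$. The slit has harmonic measure at least $c/\log R$ from every point with $|t|\le R$. To see this, compare with the Green function of $\mathbb C\setminus[0,r_0]$, which is $\log|t|+\mathrm{const}+o(1)$ at infinity.

Since $\log\|G\|$ is subharmonic and $\delta=o(1/\log L)$,
$$\sup_{0\le t\le R}\|G(t)\|\le\exp(-c'L/\log L+2\delta R)\to0.$$
By (2), it follows that
$$(\Pi\mathbf U_\tau\Pi)^mWS\Phi=WU(R)S\Phi+o(1).$$
The right side has norm at least $1/2-o(1)$. We obtain a contradiction by proving the following.

> **Claim.** For $m$ large, the $m$-step chains of heavy indices starting at a given $z_0$ have total weight $\lessapprox\lambda^{-n}$.

Indeed, the Claim bounds the absolute column sums of $(\Pi\mathbf V_\tau\Pi)^m$. Its operator norm is then $\lessapprox(\#Z)^{1/2}\lambda^{-n}$, which tends to zero.

### The Claim in general

Given $z_0$, let $j(z_0)$ be the largest $j$ such that
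$$\|\mathcal J_v(s)\|\le\lambda^{1/2-2\varepsilon}\qquad\text{for all }v\in\Omega(z_0),\ 0\le s\le j\tau.$$
Put $t=j(z_0)\tau$. The comparison bounds give $j(z_0)\ge1$ and
$$(\tfrac12-2\varepsilon)L/b-\tau-C\le t\le L/a.$$
The geodesics with directions in $\Omega(z_0)$ stay within $O(\lambda^{-\varepsilon})$ of one another in phase space up to time $t$. In particular, Lemma 4 applies.

By maximality, some $v\in\Omega(z_0)$ has $\|\mathcal J_v(t)\|\gtrsim\lambda^{1/2-2\varepsilon}e^{-b\tau}$. The other $d-1$ singular values are $\gtrsim e^{at}$. Thus
$$(\det\mathcal J_v(t))^{-1/2}\lessapprox\lambda^{-\frac14(1+(d-1)a/b)}e^{db\tau/2}=\lambda^{2\kappa-d/2}e^{db\tau/2}.$$
By (4), Lemma 3 and uniform continuity of $\mathfrak m$, the same bound holds for the weight of every $j(z_0)$-step chain from $z_0$. Those ending at a heavy index therefore have total weight
$$\lessapprox\mathcal N\lambda^{2\kappa-d/2}e^{db\tau/2}\le\lambda^{\alpha/2-2\alpha+\alpha/20}.$$
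For small $\varepsilon$ and large $\lambda$, this total weight is at most $\lambda^{-\alpha}$.

Cut an $m$-step heavy chain into successive blocks, where a block starting at $z$ has $j(z)$ steps. There are at least $aR/L-1$ complete blocks.

The remaining piece has duration less than $L/a$. It has $O(\lambda^{n+db/a})$ possible endpoints, so its total weight is $\lessapprox\lambda^{n+db/a}$. Summing block by block bounds the total weight by
$$\lessapprox\lambda^{n+db/a-\alpha(aR/L-1)}.$$
This proves the Claim for large $m$.

### The Claim for hyperbolic surfaces, with $\kappa=1/20$

Rescale so that the curvature is $-1$. Now $\nu=\lambda^{-\alpha/10}$ and $\eta=\nu^3$, so
$$|E|\eta^{-2}\le\lambda^{-1/10-6\alpha/5}.\tag{7}$$

*Step 1: covering the heavy indices.* Lift each $z\in X$ to a fixed compact fundamental domain. In the Klein model, $\gamma_z$ is a straight line $\ell_z$, and $T_z$ lies in its $O(\rho)$-neighbourhood. Using the usual metric on lines meeting the disc,
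$$|T_z\cap T_{z'}|\lesssim\frac{\rho^2}{\rho+\operatorname{dist}(\ell_z,\ell_{z'})}.$$

Let $k_0=\lfloor\log(1/\rho)\rfloor$. Choose a maximal $X'\subset X$ with this property: for every integer $k\le k_0$, each ball of radius $e^{-k}$ contains at most $e^{k_0-k}$ of the lines $\ell_z$, $z\in X'$, counted with multiplicity.

Then $\sum_{z'\in X'}|T_z\cap T_{z'}|\lesssim\rho L$. Córdoba's argument [C], which applies Cauchy–Schwarz to $\sum_{z\in X'}1_{T_z}$ on the lift of $E$, gives
$$(\eta r\#X')^2\lesssim|E|\rho L\,\#X'.$$
Hence $\rho\#X'\lessapprox|E|\eta^{-2}$.

By maximality, every $z\in X$ has a scale $k\le k_0$ at which $B(\ell_z,2e^{-k})$ contains at least $\frac12e^{k_0-k}$ lines from $X'$. For $z\in X'$, take $k=k_0$. Among the lines assigned to scale $k$, choose a maximal $5e^{-k}$-separated family. It has $O(e^k\rho\#X')$ members.

Give these lines both orientations, and parametrize them by hyperbolic arclength from the point nearest the origin. By (7), we obtain families $\mathcal G_k$ of geodesics with
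$$\#\mathcal G_k\le e^k\lambda^{-1/10-\alpha}.\tag{8}$$
In particular, only scales $L/10\le k\le L/2$ occur. Every lifted heavy index is within $O(e^{-k})$ of $\iota\dot\sigma(s)$ for some $k\le k_0$, $\sigma\in\mathcal G_k$, $\iota\in\Gamma$ and $s=O(1)$.

*Step 2: coding the chains.* Let $\gamma$ be the geodesic of a heavy chain, as in Lemma 3. The geodesic flow expands distances by at most $e^{|s|}$ in time $s$. Apply Step 1 to the index of the chain nearest in time to a given $t_*\in[0,R]$. This gives $k$, $\sigma\in\mathcal G_k$ and $\iota\in\Gamma$ such that
$$\operatorname{dist}(\gamma(t_*+s),\iota\sigma(s))\le2\tau\qquad(|s|\le k).\tag{9}$$

Put $H=3L/10$, $s_0=0$ and $p_0=x_0$. As long as $s_i\le R-L$, apply (9) at $t_*=s_i+H$, record $(k,\sigma,\iota)$, and set
$$s_{i+1}=s_i+H+k,\qquad p_{i+1}=\iota\sigma(k).$$
At each stage, $p_i$ is within $2\tau$ of $\gamma(s_i)$.

The point $\iota\sigma(-\min\{H,k\})$ lies within $(H-k)_++4\tau$ of $p_i$. Given $p_i$, $k$ and $\sigma$, volume counting leaves $O(e^{(H-k)_++4\tau})$ choices for $\iota$.

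Give each recorded triple the weight $e^{-(H+k)/2}$. By (8) and $|H-k|\le L/5$, the possible triples at one stage have total weight at most
$$C\sum_k\lambda^{-1/10-\alpha}e^{|H-k|/2+4\tau}\le CL\lambda^{-\alpha}e^{4\tau}\le\lambda^{-\alpha/2}.$$

The procedure stops after $I\ge R/L-1$ stages, with $R-L<s_I\le R$. The product of the weights of the recorded triples is $e^{-s_I/2}\ge e^{-R/2}$. The endpoint $x_m$ lies within $2L$ of $p_I$, which leaves $O(\lambda^4)$ choices for $z_m$.

Each endpoint determines $\lessapprox1$ chains, each of weight $O(e^{-R/2})$. The total weight is therefore
$$\lessapprox\lambda^4\sum_{I\ge R/L-1}\lambda^{-\alpha I/2}.$$
For large $m$ this proves the Claim, and with it Theorem 1. ∎

## 6. Proof of Theorem 2

If the theorem fails, there is $\theta'\in(0,\theta)$ and a sequence of normalized quasimodes with
$$K^2\ge\lambda^{d/2}e^{-dat_0/2},\qquad t_0=\frac{\theta'L}{2b}.$$
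Consider
$$F(t)=\frac{\langle U(t)S\Phi,S\Phi\rangle}{\|S\Phi\|_2^2}=\int_0^\delta e^{-its}\,d\mu(s),$$
where $\mu$ is a probability measure.

The function $F$ is entire and bounded by one in the lower half-plane. Also $|F|$ is even on $\mathbb R$, and $F(-iy)\ge e^{-\delta y}$ for $y>0$. The Poisson inequality for $\log|F|$ gives
$$\frac2\pi\int_0^\infty\frac{y\log(1/|F(t)|)}{t^2+y^2}\,dt\le\delta y.$$
Divide by $y$ and let $y\downarrow0$:
$$\int_0^\infty\log\frac1{|F(t)|}\,\frac{dt}{t^2}\le\frac{\pi\delta}2.\tag{10}$$

Fix $s\in(\theta',1)$ and put $t=sL/(2b)$. Choose a fixed $m$ with $\tau=t/m\le c_0L$. By (2), Lemma 1 and Corollary 5,
$$|F(t)|\lessapprox\nu+\nu^{-(n+3)}e^{-da(t-t_0)/2}.$$
Take $\nu=\exp\big(-\frac{da(t-t_0)}{2(n+4)}\big)$, which lies in $[\lambda^{-1},1]$. Since $\varepsilon$ is arbitrary,
$$\liminf_{\lambda\to\infty}\frac{2b}L\log\frac1{|F(sL/2b)|}\ge\frac{da(s-\theta')}{2(n+4)}.$$
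Fatou's lemma and (10) now yield
$$\theta'-1-\log\theta'=\int_{\theta'}^1\frac{s-\theta'}{s^2}\,ds\le\frac{\pi(n+4)\delta}{(n-1)a}\le\frac{6\pi\delta}a.$$
The left side is strictly decreasing in $\theta'\in(0,1)$. This contradicts $\theta'<\theta$. ∎

## 7. Proof of Theorem 3

### Upper bound

If the bound fails, there is a sequence of normalized admissible $\Phi$ with $K\ge\lambda^{\frac d4(1-a\beta')}$, where we may fix
$$0<\beta'<\beta<\min\{\pi/w,1/(2b)\}.$$
Fix a large $m$ and put $\tau=\beta L/m$.

Let $\mu$ be the spectral measure of $P-\lambda$ in the state $\Phi$. The hypothesis reads
$$\int s^2(2\lambda+s)^2d\mu(s)\le(2w\lambda/L)^2.$$
Since $s\ge-\lambda$ on the support of $\mu$, it implies
$$\int s^2d\mu=O(L^{-2}),\qquad\int_{|s|\le1}s^2d\mu\le(1+o(1))\frac{w^2}{L^2}.$$
Thus $\|S\Phi-\Phi\|_2\to0$ and
$$\operatorname{Re}\langle U(\tau)\Phi,\Phi\rangle\ge1-\frac{(w\beta)^2}{2m^2}-o(1).\tag{11}$$

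Put $u=WS\Phi$ and $\mathbf C=\Pi\mathbf U_\tau\Pi$. Choose $\nu$ to be a sufficiently small negative power of $\lambda$, and then choose $\varepsilon$ small. Lemma 1 and Corollary 5 give
$$\|u\|\to1,\qquad\|(1-\Pi)u\|\to0,\qquad\|\mathbf C^m\|\to0.$$

We use the argument behind the Haagerup–de la Harpe bound for nilpotent contractions [HH]. By unitary dilation, the sequence $\langle\mathbf C^ju,u\rangle$ is positive definite when extended to $j<0$ by conjugation. Along a subsequence it converges termwise to a positive definite sequence $(c_j)$, with $c_0=1$ and $c_j=0$ for $|j|\ge m$.

These are the coefficients of a nonnegative trigonometric polynomial of degree at most $m-1$. Fejér's inequality gives $|c_1|\le\cos\frac\pi{m+1}$. Together with (2) and (11), this gives
$$1-\frac{(w\beta)^2}{2m^2}\le\cos\frac\pi{m+1}.$$
For large $m$ this contradicts $w\beta<\pi$.

### Lower bound

Assume the curvature is $-1$. We prove the lower bound for every $w>\pi$. The example is a time average of a wave packet, as in the scarring constructions of [Br, EN].

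Fix $\beta\in(\pi/(2w),1/2)$. The first Dirichlet eigenvalue of $(-\beta,\beta)$ is less than $w^2$. So there is $f\in C_c^\infty(-\beta,\beta)$ with $\|f'\|_2<w\|f\|_2$. Put
$$B=\hat f(L(P-\lambda))=\int f(s)U(sL)\,ds,\qquad Q=\frac L{2\lambda}(P^2-\lambda^2).$$

If $\hat F\in C_c^\infty(-1,1)$, the Selberg trace formula gives
$$\operatorname{Tr}F(L(P-\lambda))=\Big(c_M\int F+o(1)\Big)\frac{\lambda^d}L,\qquad c_M>0.\tag{12}$$
Indeed, the identity term gives the main term. Only closed geodesics of length $\ell\le L$ occur, and each contributes $O(e^{-d\ell/2})$. There are $O(e^{d\ell})$ of length at most $\ell$, so their total is $O(\lambda^{d/2})$. Replacing the Selberg parameters $(\lambda_j^2-d^2/4)^{1/2}$ by $\lambda_j$ costs $O(L\lambda^{d-1})$.

Since $Q=L(P-\lambda)\big(1+\frac{P-\lambda}{2\lambda}\big)$, summing over the full Parseval frame and using (12) gives
$$\sum_z\big(w^2\|B\varphi_z\|_2^2-\|QB\varphi_z\|_2^2\big)=\big(2\pi c_M(w^2\|f\|_2^2-\|f'\|_2^2)+o(1)\big)\frac{\lambda^d}L.$$
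The operator $B$ is microlocalized to $|\xi|_g=1$. Hence the indices with $|\xi_z|_g\notin[1/2,2]$ contribute $O(\lambda^{-\infty})$ to $\sum\|B\varphi_z\|_2^2$.

There are $O(\lambda^n)$ other indices. For one of them, $\Phi=B\varphi_z$ satisfies
$$w^2\|\Phi\|_2^2-\|Q\Phi\|_2^2\gtrsim(\lambda L)^{-1}.$$
So $\Phi$ is admissible, and $\|\Phi\|_2\ge\lambda^{-1}$ for large $\lambda$.

It remains to localize $\Phi$. The packet $\varphi_z$ is microlocalized in a $\rho$-ball. Apply Egorov's theorem for symbols varying at scale $\rho$, one unit of time at a time. The time-one geodesic flow is $e$-Lipschitz on $S^*M$, so the localization radii satisfy $\rho_{j+1}\le e\rho_j+C\rho$. The $O(L)$ errors sum to $O(\lambda^{-\infty})$.

Thus, for $|t|\le\beta L$, the function $U(t)\varphi_z$ is $O(\lambda^{-\infty})$ in $L^2$ outside the ball of radius $C\rho e^{|t|}$ about $\gamma_z(t)$. So $\Phi$ is negligible outside a set of volume $O(L(\rho\lambda^\beta)^d)$. By Cauchy–Schwarz,
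$$\|\Phi\|_1\lessapprox\lambda^{-\frac d4(1-2\beta)}\|\Phi\|_2.$$
Letting $\varepsilon\downarrow0$ and $\beta\downarrow\pi/(2w)$ gives
$$\Lambda^*(\lambda,w)\ge\lambda^{\frac d4(1-\pi/w)-o(1)}.$$
For $w\ge2\pi$ this matches the upper bound. ∎
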